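# Complex multiplication in the Jacobians of congruence curves

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that only finitely many curves uniformized by congruence arithmetic Fuchsian groups have a Jacobian with complex multiplication. More precisely, the CM part of the Jacobian of such a curve of genus $g$ has dimension $o(g)$. The statement is uniform: the totally real field, the quaternion algebra and the level structure may all vary, and the degree of the field need not be bounded. The proof moves each CM form of weight two to a form of weight one, essentially without changing its types at the finite places. It needs neither class number estimates nor prime ideals of small norm.

# Introduction

Abelian varieties with complex multiplication are classified by their CM types. Deciding which of them are Jacobians is much harder. One therefore fixes a natural class of curves and asks which of its members have a CM Jacobian. Two familiar classes are:

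- the curves with many automorphisms, for which the question was studied by Wolfart [Wo];
- the modular curves, the Shimura curves and their quotients.

We treat the second class, over all totally real fields at once.

### Congruence curves

Let $F$ be a totally real field. Let $B$ be a quaternion algebra over $F$ that splits at exactly one real place. A lattice $\Gamma\subset\mathrm{PSL}_2(\mathbb R)$ is a *congruence lattice* if, for some $F$ and $B$, a conjugate of $\Gamma$ contains the image of a congruence subgroup of the norm one group $B^1$.

Put $Y(\Gamma)=\Gamma\backslash\mathbb H$. Let $X(\Gamma)$ be the associated compact curve and $g(\Gamma)$ its genus. Let $g_{\rm CM}(\Gamma)$ be the sum of the dimensions of the simple CM factors of its Jacobian over $\mathbb C$, counted with multiplicity.

The Klein quartic has $g_{\rm CM}=g$. So do all Fermat curves. These are uniformized by subgroups of finite index in $\mathrm{PSL}_2(\mathbb Z)$, so the congruence condition cannot be dropped below.

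### The main result

**Theorem A.** *For each $\varepsilon>0$, only finitely many conjugacy classes of congruence lattices satisfy $g_{\rm CM}(\Gamma)\ge\varepsilon\, g(\Gamma)$.*

**Corollary.** *Only finitely many curves $X(\Gamma)$, with $\Gamma$ a congruence lattice, have a Jacobian with complex multiplication.*

In particular, only finitely many congruence Hurwitz curves have a CM Jacobian. Also, the surface $X(\Gamma)\times X(\Gamma)$ has maximal Picard number in only finitely many cases. Indeed, that property forces the Jacobian to be isogenous to a power of a CM elliptic curve [Be].

Theorem A comes from an inequality for each individual lattice. Let $Y_R(\Gamma)\subset Y(\Gamma)$ be the image of the set of points moved by less than $2R$ by some nontrivial element of $\Gamma$.

**Theorem B.** *For every congruence lattice $\Gamma$ and every $R\ge1$,*
$$g_{\rm CM}(\Gamma)\ \ll\ \frac{\operatorname{vol}Y(\Gamma)}{R}+\operatorname{vol}Y_R(\Gamma).$$
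*The implied constant is absolute.*

### Relation to earlier work

Ekedahl and Serre [ES] asked whether curves with completely decomposable Jacobian have bounded genus. Congruence curves supply the largest known examples [PS], [Au]. Serre [Se] proved that only finitely many $J_0(N)$ are isogenous over $\mathbb Q$ to products of elliptic curves. Kumar, Mondal, Ross and Xue [KMRX] proved that only finitely many are supersingular modulo a given prime.

Both proofs use the distribution of Hecke eigenvalues at a small prime. When $F$ varies, such a prime need not exist.

Finiteness theorems over all totally real fields are known for other properties. Long, Maclachlan and Reid [LMR] treat bounded genus, and Qiu [Qi] treats vanishing conditions related to modified diagonal cycles. Frączyk [Fr] and Frączyk–Raimbault [FR] proved that congruence surfaces converge to $\mathbb H$ in the sense of Benjamini and Schramm. This is the deep input in passing from Theorem B to Theorem A. I know of no earlier bound $g_{\rm CM}=o(g)$ that is uniform in $F$.

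Two ideas in the proof have classical precedents. The CM families of Hida theory also connect weight two with weight one, although the level changes there. The scarcity of weight one forms on a surface of large injectivity radius is an instance of the principle of DeGeorge and Wallach [DW].

### Outline and organization of the material

Part I proves the theorems, assuming three results from Part II. Section 2 bounds $g_{\rm CM}$ by a sum over Hecke characters. Section 3 changes the infinity types of these characters. The essential point is that the resulting weight one forms belong to a bounded number of multiplier systems, however many CM fields occur. Section 4 concludes.

In Part II, Section 5 compares local representations on compact-mod-center subgroups. Section 6 counts weight one forms.

### Potential further investigations

I do not obtain a power saving in Theorem A, nor an explicit bound for the genus in the Corollary. The method does not see elliptic factors without complex multiplication. It therefore does not settle the question of Ekedahl and Serre for congruence curves.

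# Part I — The global argument

## 1. Notation

All implied constants are absolute.

### 1.1. The lattice

Let $N=[F:\mathbb Q]$, and let $\tau$ be the real place at which $B$ splits. Write $\mathbb A$ and $\mathbb A_f$ for the adèles and finite adèles of $F$. Write $F_\infty^+$ for the identity component of $(F\otimes\mathbb R)^\times$, and $\nu$ for the reduced norm.

The lattice $\Gamma$ lies in $B_+^\times/F^\times$, where $+$ means that $\nu$ is totally positive [Bo]. Let $\widetilde\Gamma\subset B_+^\times$ be its preimage. For $\gamma\in B_+^\times$, let $\gamma_\tau\in\mathrm{SL}_2(\mathbb R)$ be its image at $\tau$ divided by the positive square root of its determinant.

The group $\Gamma$ is commensurable with the image of the norm one group of a maximal order $\mathcal O$. Hence, for each finite $v$, the group $\widetilde\Gamma$ lies in an open subgroup $C_v\subset B_v^\times$ that is compact modulo the center. For almost all $v$ we take $C_v=F_v^\times\mathcal O_v^\times$.

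### 1.2. Dihedral representations

Let $K/F$ be a CM extension, with conjugation $c$, norm $\mathrm{Nm}$ and quadratic character $\chi_K$. Extend each real embedding $\sigma$ of $F$ to $K$. For $n=(n_\sigma)\in\mathbb Z^N$, put
$$z^{[n]}=\prod_\sigma\bigl(\sigma z/|\sigma z|\bigr)^{n_\sigma}.$$

Let $\Theta_K(n)$ be the set of Hecke characters of $K$ with archimedean component $z^{[n]}$. We take these modulo multiplication by $\chi\circ\mathrm{Nm}$, where $\chi$ is a Hecke character of $F$ of finite order. A *twist* of an automorphic representation will mean a twist by such a $\chi\circ\nu$.

For $\theta\neq\theta^c$, let $\pi(\theta)$ be the transfer to $B^\times(\mathbb A)$ of the cuspidal representation induced from $\theta$ [JL]. The transfer exists exactly when, at each place $v$ ramified in $B$, the algebra $K_v$ is a field and $\theta_v$ does not factor through the norm. Let $\pi_f(\theta)$ be its finite part. Put $\pi_f(\theta)=0$ if there is no transfer.

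The archimedean components are as follows.

- At $\sigma\ne\tau$, the component is the unitary representation of dimension $|n_\sigma|$ that is trivial on the positive scalars.
- At $\tau$, it is the discrete series of weight two if $n_\tau=\pm1$.
- At $\tau$, it is the principal series $\pi(1,\mathrm{sgn})$ if $n_\tau=0$. Its vectors of weight $1$ and $-1$ are holomorphic and antiholomorphic, respectively.

If $(\theta/\theta^c)^2\neq1$, then $1$ and $\chi_K$ are the only characters whose twists fix $\pi(\theta)$; see [LL].

### 1.3. Forms of weight one

Let $\rho$ be a finite-dimensional unitary representation of the preimage of $\Gamma$ in $\mathrm{SL}_2(\mathbb R)$. Let $M(\Gamma,\rho)$ be the space of holomorphic vector-valued functions on $\mathbb H$ with
$$f(\gamma z)=(c_\gamma z+d_\gamma)\rho(\gamma)f(z),\qquad \int_{Y(\Gamma)}|f(z)|^2\,y\,\frac{dx\,dy}{y^2}<\infty .$$
Here $(c_\gamma,d_\gamma)$ is the lower row of $\gamma$.

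## 2. From automorphic representations to the curve

Let $\pi=\pi_\tau\otimes V\otimes\pi_f$ be one of the representations above, where $V$ collects the real places other than $\tau$. Fix a weight vector $e\in\pi_\tau$. For $u\in\pi_f$, define $f_u:\mathrm{SL}_2(\mathbb R)\to V^\vee$ by
$$\langle f_u(h),w\rangle=(e\otimes w\otimes u)(h),\qquad w\in V.$$
Left invariance under $B^\times$ gives
$$f_{\gamma u}(\gamma_\tau h)=V^\vee(\gamma)f_u(h),\qquad\gamma\in B_+^\times. \tag{2.1}$$

### 2.1. Weight two

For $n\in\{\pm1\}^N$, put
$$D_K(n)=\sum_{\theta\in\Theta_K(n)}\dim\pi_f(\theta)^{\widetilde\Gamma}.$$

**Lemma 2.1.** *We have $g_{\rm CM}(\Gamma)\le\sum_K\sum_{n\in\{\pm1\}^N}D_K(n)$.*

*Proof.* Choose a compact open $U\subset B^\times(\mathbb A_f)$ with $B_+^\times\cap U\subset\widetilde\Gamma$. This is possible by Chevalley's congruence theorem for units. The identity component of the compact Shimura curve $M_U$ then covers $X(\Gamma)$.

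The holomorphic differentials on $M_U$ form the space $\bigoplus\pi_f^U$, with $\pi$ of parallel weight two. The Jacobian decomposes accordingly up to isogeny. Its $\ell$-adic cohomology is a sum of the irreducible two-dimensional Galois representations $r_\pi$, which have Hodge–Tate weights $0$ and $1$; see [Ca1] and [YZZ, Ch. 3].

Suppose that the factor belonging to $\pi$ has a CM quotient over $\mathbb C$. After replacing $\pi$ by a Galois conjugate, $r_\pi$ becomes reducible on an open normal subgroup. It is not scalar there, because its weights are distinct. By Clifford theory it is induced from a quadratic extension $K$.

Thus $\pi\cong\pi\otimes\chi_K$, and this property is invariant under Galois conjugation. By [LL], we have $\pi=\pi(\theta)$. The archimedean components force $K$ to be CM and $n\in\{\pm1\}^N$.

It follows that the differentials coming from the CM part of the Jacobian of $X(\Gamma)$ are sums of functions $f_u$ with $u\in\pi_f(\theta)$. Twists of $\pi(\theta)$ give the same functions, since $\chi\circ\nu$ is trivial on $\mathrm{SL}_2(\mathbb R)$. So one representative of each twist class suffices.

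The group $F^\times$ acts trivially on $\pi_f(\theta)$, and each vector is fixed by a subgroup of finite index in $\Gamma$. By (2.1) and averaging, each $\Gamma$-invariant sum of functions $f_u$ comes from invariant vectors $u$. ∎

### 2.2. Weight one

Now let $\pi_\tau=\pi(1,\mathrm{sgn})$. Choose $e^+$ of weight $1$ and put $e^-=je^+$, where $j=\mathrm{diag}(-1,1)\in B_\tau^\times$. Let $f_u^\pm$ be the corresponding functions.

**Lemma 2.2.** *Let $\pi_i=\pi(\theta_i)$ be pairwise twist-inequivalent, with the same archimedean component $\pi(1,\mathrm{sgn})\otimes V$. The fields $K_i$ may differ. Assume $(\theta_i/\theta_i^c)^2\ne1$. Then the map*
$$\bigoplus_i\pi_{i,f}\ni(u_i)\longmapsto\Bigl(\sum_i f^+_{u_i},\ \sum_i f^-_{u_i}\Bigr)$$
*is injective.*

*Proof.* Suppose that both sums vanish. Choose a compact open $U$ that fixes the finitely many nonzero $u_i$, and on which their characters $\chi_{K_i}\circ\nu$ are trivial. For $w\in V$, put $\phi_i^\pm=e^\pm\otimes w\otimes u_i$.

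The function $\sum_i\phi_i^\pm$ vanishes on
$$B^\times\,B^1(F\otimes\mathbb R)\,F_\infty^+\,U=\nu^{-1}\bigl(F^\times F_\infty^+\nu(U)\bigr).$$
The equality follows from strong approximation and Eichler's norm theorem.

The characteristic function of this set is the average of $\chi\circ\nu$ over the characters of the finite group $\mathbb A^\times/F^\times F_\infty^+\nu(U)$. Therefore
$$\sum_i\sum_\chi(\chi\circ\nu)\,\phi_i^\pm=0.$$
Taking the $\pi_i$-isotypic part gives $(1+\chi_{K_i}\circ\nu)\phi_i^\pm=0$.

So both $\phi_i^+$ and $\phi_i^-$ vanish where $\chi_{K_i}\circ\nu=1$. But $\phi_i^-(h)=\phi_i^+(hj)$ and $\chi_{K_i}(\nu(j))=-1$. Hence $\phi_i^+$ vanishes everywhere, and $u_i=0$. ∎

For a unitary character $\mu$ of $\widetilde\Gamma$, let $\pi_f[\mu]$ be the $\mu$-eigenspace. If it is nonzero, then $\mu$ agrees on $F^\times$ with the central character of $\pi_f$. In that case $\rho=\mu^{-1}V^\vee$ factors through $\gamma\mapsto\gamma_\tau$.

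For $u\in\pi_f[\mu]$, formula (2.1) shows that $f_u^+$ defines an element of $M(\Gamma,\rho)$. Likewise, $\overline{f_u^-}$ defines an element of $M(\Gamma,\bar\rho)$. Lemma 2.2 and Proposition 6.1 therefore give
$$\sum_i\dim\pi_{i,f}[\mu]\ \ll\ \dim V\cdot\mathcal E_R(\Gamma),\qquad \mathcal E_R(\Gamma):=\frac{\operatorname{vol}Y(\Gamma)}{R}+\operatorname{vol}Y_R(\Gamma). \tag{2.2}$$

## 3. Changing the infinity type

For finite $v$, put
$$\mathcal K_v=\{z\in K_v^\times: z/z^c\text{ is a unit}\}.$$
Let $\mathcal K$ be the corresponding open subgroup of the finite idèles of $K$, and put $E=K^\times\cap\mathcal K$.

By Kronecker's theorem and Hilbert 90, the map $z\mapsto z/z^c$ identifies $E/F^\times$ with the group $\boldsymbol\mu_K$ of roots of unity in $K$. Let $w_K$ be its order.

A unitary character of an open subgroup of the idèle class group extends to the whole group. This gives the following principle:

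> $(*)$ A unitary character of $K_\infty^\times\mathcal K$ that is trivial on $E$ extends to a Hecke character of $K$.

### 3.1. Case: $F\neq\mathbb Q$

Fix a real place $\sigma_0\ne\tau$. The quaternion algebra ramified exactly at $\tau$ and $\sigma_0$ is split by $F(\sqrt{-1})$. It thus has the form $(-1,d)_F$.

The quadratic character $\omega$ of $F(\sqrt d)$ then satisfies $\omega_v(-1)=-1$ exactly at $\tau$ and $\sigma_0$. For each finite $v$, we can therefore choose a unitary character $\lambda_v$ with $\lambda_v^2=\omega_v$. We take it unramified whenever $\omega_v$ is. Put
$$\lambda=\bigotimes_{v<\infty}\lambda_v,\qquad \mu=\lambda\circ\nu\ \text{ on }\widetilde\Gamma .$$
These characters do not depend on $K$. For $a\in F^\times$, we have
$$\lambda(a^2)=\mathrm{sgn}(\tau a)\,\mathrm{sgn}(\sigma_0a). \tag{3.1}$$

Let $W$ be an absolute constant, chosen below. Define
$$\mathcal N=\{\pm1\}^N,$$
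$$\mathcal N'=\{n':\ n'_\tau=0,\ \ n'_{\sigma_0}\in\{2,4,\dots,2W\},\ \ n'_\sigma=\pm1\text{ otherwise}\}.$$
For $n'\in\mathcal N'$, put
$$D'_K(n')=\sum_{\theta\in\Theta_K(n')}\dim\pi_f(\theta)[\mu].$$

**Definition.** The *class* of $n\in\mathcal N$ is the character $z\mapsto z^{[n]}$ of $E$. The *class* of $n'\in\mathcal N'$ is the character $z\mapsto z^{[n']}\lambda(\mathrm{Nm}\,z)$ of $E$.

By (3.1), all these characters agree on $F^\times$. There are thus $w_K$ possible classes.

**Lemma 3.1.** *If $n$ and $n'$ have the same class, then $D_K(n)=D'_K(n')$.*

*Proof.* By $(*)$, there is a Hecke character $\psi$ with archimedean component $z^{[n'-n]}$ that equals $\lambda\circ\mathrm{Nm}$ on $\mathcal K$. Multiplication by $\psi$ is a bijection $\Theta_K(n)\to\Theta_K(n')$.

At a finite nonsplit place, $\psi_v$ factors through the norm. At the real places ramified in $B$, both $n_\sigma$ and $n'_\sigma$ are nonzero. Hence $\pi(\theta)$ exists if and only if $\pi(\theta\psi)$ does.

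By Proposition 5.1, there are isomorphisms
$$\pi_v(\theta\psi)|_{C_v}\cong\bigl(\pi_v(\theta)\otimes\lambda_v\circ\nu\bigr)|_{C_v}.$$
At almost all places they can be normalized to match the spherical vectors. Their tensor product identifies $\pi_f(\theta\psi)[\mu]$ with $\pi_f(\theta)^{\widetilde\Gamma}$. ∎

The number $w_K$ is unbounded. The next lemma shows that this does not force us to use large weights.

**Lemma 3.2.** *There are absolute constants $W$ and $C$ such that, for every $K$, each class contains at most $C$ times as many elements of $\mathcal N$ as of $\mathcal N'$.*

*Proof.* Write $w=w_K$. Since $\varphi(w)\le2N$, we have $w\le8N^2$. For $z\in E$ and $\zeta=z/z^c$, increasing $n_\sigma$ by $2$ multiplies $z^{[n]}$ by $\sigma\zeta$.

By orthogonality on $\boldsymbol\mu_K$, a given class contains $\frac{2^N}{w}(1+\delta)$ elements of $\mathcal N$, where
$$|\delta|\le\sum_{\zeta\ne1}\prod_\sigma\frac{|1+\sigma\zeta|}{2}.$$

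The term $\zeta=-1$ vanishes. For the other terms, $-\zeta$ has order $m>2$. The norm of $1+\zeta$ from $\mathbb Q(\zeta)$ to $\mathbb Q$ is $\ell$ if $m$ is a power of a prime $\ell$, and is $1$ otherwise. Since $\ell^{1/\varphi(m)}\le\sqrt3$, each product is at most $(\sqrt3/2)^N$. Thus
$$|\delta|\le w(\sqrt3/2)^N.$$

Similarly, the class contains $\frac{2^{N-2}}{w}(1+\delta')$ elements of $\mathcal N'$ with $n'_{\sigma_0}=2$. The products bounding $\delta'$ omit the factors at $\tau$ and $\sigma_0$. For $\zeta\ne-1$, each omitted factor is at least $\sin(\pi/w)\ge2/w$. Hence, for $N\ge3$,
$$|\delta'|\le w^3(\sqrt3/2)^N.$$

Choose $N_0\ge3$ so that both bounds are at most $1/2$ for all $N\ge N_0$. For those degrees, $C=12$ works.

Put $W=8N_0^2$. If $N<N_0$, then $W\ge w$. The character $\zeta\mapsto\sigma_0\zeta$ generates the dual of $\boldsymbol\mu_K$. Varying $n'_{\sigma_0}$ therefore produces every class, and $C=2^{N_0}$ works. ∎

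**Proposition 3.3.** *If $F\ne\mathbb Q$, then $g_{\rm CM}(\Gamma)\ll\mathcal E_R(\Gamma)$.*

*Proof.* Lemmas 2.1, 3.1 and 3.2 give
$$g_{\rm CM}(\Gamma)\ll\sum_K\sum_{n'\in\mathcal N'}D'_K(n').$$
For each character $\theta$ on the right, $\theta/\theta^c$ has infinite order at $\sigma_0$. The twist class of $\pi(\theta)$ therefore determines $K$. It also determines the class of $\theta$ in $\Theta_K(n')$, since the condition $n'_{\sigma_0}>0$ excludes $\theta^c$.

Only $W$ representations $V$ occur, each of dimension at most $2W$. The character $\mu$ is the same throughout. Apply (2.2) to each $V$. ∎

### 3.2. Case: $F=\mathbb Q$

There is no second real place, and we use the prime $7$ instead. Let $P=1+7^3\mathcal O_7$, where $\mathcal O_7$ is a maximal order of $B_7$.

A compact-mod-center subgroup of $\mathrm{GL}_2(\mathbb Q_7)$ stabilizes a vertex or an edge of the tree. In the division case, $B_7^\times$ is itself compact modulo the center. We may therefore choose $\mathcal O_7$ so that
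$$\widetilde\Gamma_1=\{\gamma\in\widetilde\Gamma:\gamma\in\mathbb Q_7^\times P\}$$
has absolutely bounded index in $\widetilde\Gamma$. Its image $\Gamma_1$ is a congruence lattice, and $\mathcal E_R(\Gamma_1)\ll\mathcal E_R(\Gamma)$.

Let $\omega$ be the quadratic character of $\mathbb Q(\sqrt{-7})$. For finite $v\ne7$, choose an unramified square root $\lambda_v$ of $\omega_v$, and put $\lambda=\bigotimes_{v\ne7,\infty}\lambda_v$.

Let $\mu_7$ be the character of $\mathbb Q_7^\times P$ that equals $\omega_7$ on $\mathbb Q_7^\times$ and is trivial on $P$. Put $\mu=\mu_7\cdot(\lambda\circ\nu)$ on $\widetilde\Gamma_1$. Again $\mu$ is independent of $K$.

A character of $K_7^\times$ or $\mathcal K_7$ is *tame* if it is trivial on the maximal pro-$7$ subgroup. Otherwise it is *wild*.

**Lemma 3.4.** *For each imaginary quadratic $K$, there are Hecke characters $\psi$ and $\psi'$ with the following properties.*

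1. *Both have archimedean component $z^{[-1]}$.*
2. *Both equal $\lambda_v\circ\mathrm{Nm}$ on $\mathcal K_v$ for $v\ne7$, and equal $\omega_7$ on $\mathbb Q_7^\times$.*
3. *The character $\psi_7$ is tame.*
4. *The character $\psi'_7$ has conductor exponent at most $2$ at each prime above $7$, and $\psi'_7/\psi_7'^{\,c}$ is wild.*

*Proof.* Extend $\omega_7$ to a tame unitary character $\psi_7^0$ of $\mathcal K_7$. The character
$$z\longmapsto z^{[-1]}\,\lambda(\mathrm{Nm}\,z)\,\psi_7^0(z)$$
of $E$ is trivial on $\mathbb Q^\times$. It is therefore a character of $\boldsymbol\mu_K$.

Since $7\nmid w_K$, its inverse extends to a tame character $\xi$ of the units of $K_7$. Replace $\psi_7^0(z)$ by $\psi_7^0(z)\xi(z/z^c)$. Then $(*)$ gives $\psi$.

The pro-$7$ part of the group of norm one units of $K_7$ is isomorphic to $\mathbb Z_7$. Choose a character $\xi'$ of order $7$ of the norm one units. It is trivial on $\boldsymbol\mu_K$. Multiplying the character of $\mathcal K_7$ by $\xi'(z/z^c)$ and applying $(*)$ gives $\psi'$. ∎

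**Proposition 3.5.** *If $F=\mathbb Q$, then $g_{\rm CM}(\Gamma)\ll\mathcal E_R(\Gamma)$.*

*Proof.* Conjugation exchanges the infinity types $1$ and $-1$, so it suffices to bound $\sum_KD_K(1)$. For $\theta\in\Theta_K(1)$, put
$$\theta'=\begin{cases}\theta\psi,&\theta_7/\theta_7^c\text{ wild},\\ \theta\psi',&\theta_7/\theta_7^c\text{ tame}.\end{cases}$$
Then $\theta'\in\Theta_K(0)$, and $\theta'/\theta'^c$ is wild at $7$. In particular, its square is nontrivial. Also, $\pi(\theta')$ exists whenever $\pi(\theta)$ does.

The central characters of $\pi_7(\theta)$ and $\pi_7(\theta')$ differ by $\omega_7$. Propositions 5.1 and 5.2 therefore give
$$\dim\pi_f(\theta)^{\widetilde\Gamma}\le\dim\pi_f(\theta)^{\widetilde\Gamma_1}\ll\dim\pi_f(\theta')[\mu].$$

The map $\theta\mapsto\theta'$ is at most two-to-one. The twist class of $\pi(\theta')$ determines $K$, and determines $\theta'\in\Theta_K(0)$ up to conjugation. Now apply Lemma 2.1, and then (2.2) for $\Gamma_1$. ∎

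## 4. The proof of the main theorems

Theorem B is the combination of Propositions 3.3 and 3.5. For Theorem A, we use the following result.

**Theorem 4.1 (Frączyk–Raimbault [FR]).** *Let $\Gamma_j\subset\mathrm{PSL}_2(\mathbb R)$ be pairwise non-conjugate congruence lattices. Then, for every $R$,*
$$\frac{\operatorname{vol}Y_R(\Gamma_j)}{\operatorname{vol}Y(\Gamma_j)}\to0,\qquad \frac{g(\Gamma_j)}{\operatorname{vol}Y(\Gamma_j)}\to\frac1{4\pi}.$$

*Remark.* Some authors define congruence lattices through the adjoint group, which is a narrower notion. The theorem for that notion implies it for ours, as follows.

Let $\Gamma^\#\supset\Gamma$ be the closure of $\Gamma$ in the adjoint congruence topology. The common adèlic closure of these groups contains the image of a compact open $U^1\subset B^1(\mathbb A_f)$ that depends only on $\Gamma^\#$. Commutators lift canonically to $B^1$. Hence $\Gamma$ contains the image of the congruence subgroup defined by the open group $\overline{[U^1,U^1]}$. So only finitely many $\Gamma$ share the same $\Gamma^\#$. Both limits pass to finite covers, the second by Riemann–Hurwitz and Gauss–Bonnet.

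*Proof of Theorem A.* Along any sequence of pairwise non-conjugate congruence lattices, Theorems B and 4.1 give
$$\limsup_j\frac{g_{\rm CM}(\Gamma_j)}{g(\Gamma_j)}\ll\frac1R .$$
Let $R\to\infty$. ∎

# Part II — Local analysis

## 5. The non-archimedean places

All characters in this section are unitary.

### 5.1. Characters that factor through the norm on $\mathcal K_v$

**Proposition 5.1.** *Suppose that $\pi_v(\theta)$ exists, and that $\psi_v=\lambda_v\circ\mathrm{Nm}$ on $\mathcal K_v$. Then $\pi_v(\theta\psi)$ and $\pi_v(\theta)\otimes\lambda_v\circ\nu$ have isomorphic restrictions to every open compact-mod-center subgroup $C_v$.*

*Proof.* If $K_v$ is a field, then $\mathcal K_v=K_v^\times$, and the representations themselves are isomorphic.

Otherwise $K_v=F_v\times F_v$, and $B_v$ is split. We have $\psi_v=(\lambda_v\eta,\lambda_v\eta^{-1})$ with $\eta$ unramified. We must compare the principal series induced from $(\theta_1,\theta_2)$ and from $(\theta_1\eta,\theta_2\eta^{-1})$.

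By Mackey's formula, their restrictions to $C_v$ depend only on the inducing characters restricted to the intersections of the Borel subgroup with conjugates of $C_v$. An element of such an intersection has diagonal entries of equal valuation. The two inducing characters agree on it. ∎

### 5.2. The prime $7$

**Proposition 5.2.** *In the notation of Section 3.2, suppose that $\pi_7(\theta)$ exists. Then $\pi_7(\theta)|_P$ embeds in a direct sum of $392$ copies of $\pi_7(\theta')|_P$.*

*Proof.* Let $U^1$ be the maximal pro-$7$ subgroup of $K_7^\times$.

*Case 1: $\theta_7/\theta_7^c$ is wild.* Here $\theta_7$ and $\theta'_7$ agree on $U^1$. If $K_7$ is split, Mackey's formula shows that the two restrictions to the pro-$7$ group $P$ are isomorphic.

Suppose that $K_7$ is a field. After removing a common twist through the norm, both characters are minimal of the same positive level. We use the description of the corresponding representations by types [BH, §§19, 34, 54, 56]. For both the split and the division algebra, it has the following form.

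- The representation is compactly induced from a representation $\Lambda$ of a group $J=K_7^\times J^1$.
- The group $J^1$ is an open normal pro-$7$ subgroup of $J$ containing $U^1$.
- The groups $J,J^1$ and the restriction $\Lambda|_{J^1}$ depend only on the restriction of the character to $U^1$.

Every pro-$7$ subgroup of $J$ lies in $J^1$. Mackey's formula again shows that the restrictions to $P$ are isomorphic.

*Case 2: $\theta_7/\theta_7^c$ is tame.* Squaring is bijective on $U^1$, so $\theta_7|_{U^1}$ factors through the norm. After removing a common twist, we may assume that $\theta_7$ is tame. Then $\pi_7(\theta)$ has depth zero, and $\pi_7(\theta')$ has conductor exponent at most $4$. Both have tame central character.

If $B_7$ is a division algebra, both representations are trivial on $P$, and the first has dimension at most $2$.

If $B_7$ is split, we use Casselman's theorem [Ca2, Thm. 1] in the following form. Let $\pi$ be irreducible and infinite-dimensional, with conductor exponent at most $4$ and central character $\epsilon$. As a representation of $\mathrm{GL}_2(\mathbb Z_7)$, the complement of $\pi^P$ is isomorphic to the complement of the $P$-invariants in the principal series induced from $(\epsilon,1)$.

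For tame $\epsilon$, the restriction of that principal series to $P$ is independent of $\epsilon$. Our two restrictions therefore differ only in the multiplicity of the trivial representation.

For $\pi_7(\theta)$, this multiplicity is at most $7^2\cdot8=392$. For $\pi_7(\theta')$, it is positive, because a diagonal translate of the newvector is fixed by $1+7^2\mathcal O_7$. ∎

## 6. Counting forms of weight one

The surface may have cusps, cone points and short geodesics. We need a bound that is uniform in all of these and in the multiplier.

**Proposition 6.1.** *For every lattice $\Gamma\subset\mathrm{PSL}_2(\mathbb R)$, every unitary $\rho$ and every $R\ge1$,*
$$\dim M(\Gamma,\rho)\ll\dim\rho\cdot\mathcal E_R(\Gamma).$$

Write $\|f(z)\|^2=|f(z)|^2y$. This is a function on $Y=Y(\Gamma)$.

### 6.1. A pointwise estimate

**Lemma 6.2.** *Let $(f_i)$ be an orthonormal system in $M(\Gamma,\rho)$. Suppose that at most $m$ elements of $\Gamma$ move $z$ by less than $2r$. Then*
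$$\sum_i\|f_i(z)\|^2\le\frac{m\dim\rho}{8\pi\log\cosh(r/2)}.$$

*Proof.* In the disc model centered at $z$, the mean value inequality gives
$$\int_{B(z,r)}\|f\|^2\ \ge\ \|f(z)\|^2\int_0^r\frac{2\pi\sinh s}{\cosh^2(s/2)}\,ds=8\pi\log\cosh(r/2)\,\|f(z)\|^2.$$
The left side is at most $m\int_Y\|f\|^2$. Apply Bessel's inequality to each coordinate of the evaluation map at $z$. ∎

### 6.2. The thin part

By the Margulis lemma, there is an absolute $\varepsilon_0\in(0,1]$ with the following property. The elements of $\Gamma$ that move a given point by less than $\varepsilon_0$ generate a cyclic or infinite dihedral group. Put $\varepsilon_1=e^{-3}\varepsilon_0$.

Let $Z\subset\Gamma$ be a maximal cyclic subgroup of order greater than $2$, possibly infinite. Remove its fixed point from $\mathbb H$ if it has one. The quotient by $Z$ is then a cylinder with coordinate $x+it$, where $x\in\mathbb R/\mathbb Z$. Its metric is $\ell_Z(t)^2(dx^2+dt^2)$, with
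$$\ell_Z(t)=\frac1t,\qquad \frac{a}{\cos at},\qquad\text{or}\qquad\frac{b}{\sinh bt}.$$
These are the parabolic, hyperbolic and elliptic cases. Here $a$ is the translation length and $b=2\pi/|Z|$. In each case,
$$|\ell_Z'/\ell_Z|\le3\quad\text{wherever }\ell_Z\le1. \tag{6.1}$$

Let $T_Z(\varepsilon)$ be the subcylinder $\{\ell_Z<\varepsilon\}$.

A suitable generator of $Z$ moves a point by at most $\ell_Z$. By the choice of $\varepsilon_0$, a point of $\mathbb H$ satisfies $\ell_Z<\varepsilon_0$ for at most one $Z$. So the images in $Y$ of the sets $T_Z(\varepsilon_0)$ are disjoint for non-conjugate $Z$. Each map onto its image has constant degree $[N_\Gamma(Z):Z]\le2$.

Let $\mathcal Z$ represent the conjugacy classes for which $T_Z(\varepsilon_1)$ is nonempty. By (6.1), the cylinder $T_Z(\varepsilon_0)$ extends by at least $1$ in the coordinate $t$ beyond each finite end of $T_Z(\varepsilon_1)$. It thus has area at least $\varepsilon_1^2$. Its image lies in $Y_R(\Gamma)$, so
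$$\#\mathcal Z\ll\operatorname{vol}Y_R(\Gamma). \tag{6.2}$$

Let $Y'$ be the complement in $Y$ of the closures of the images of the sets $T_Z(\varepsilon_1)$.

**Lemma 6.3.** *There is a subspace $M'\subset M(\Gamma,\rho)$, of codimension at most $2\dim\rho\cdot\#\mathcal Z$, such that*
$$\int_Y\|f\|^2\le2\int_{Y'}\|f\|^2\qquad\text{for all }f\in M'.$$

*Proof.* Fix $Z\in\mathcal Z$, and write $f(z)\,dz^{1/2}=h(s)\,ds^{1/2}$ with $s=x+it$. Then $h(s+1)=Ah(s)$ for a unitary matrix $A$ independent of $f$.

Diagonalize $A$. Each coordinate of $h$ has an expansion $\sum_\beta c_\beta e^{2\pi i\beta s}$, where $\beta$ runs through a coset of $\mathbb Z$ in $\mathbb R$. Its contribution to $\int\|f\|^2$ over a subcylinder is
$$\sum_\beta|c_\beta|^2\int e^{-4\pi\beta t}\,\ell_Z(t)\,dt .$$

Define $M'$ by requiring $c_\beta=0$ for $|\beta|<1$, for every coordinate and every $Z\in\mathcal Z$. This gives the stated codimension.

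For $|\beta|\ge1$, consider the logarithmic derivative of $e^{-4\pi\beta t}\ell_Z(t)$ on $T_Z(\varepsilon_0)$. By (6.1), it has constant sign and absolute value at least $4\pi-3>1$.

If the function increases towards an infinite end, square integrability forces $c_\beta=0$. Otherwise it increases towards a finite end of the $t$-interval of $T_Z(\varepsilon_1)$. Its integral over that interval is then at most its value at that end. This value is at most its integral over the adjacent interval of length $1$.

Summing over $\beta$ gives
$$\int_{T_Z(\varepsilon_1)}\|f\|^2\le\int_{T_Z(\varepsilon_0)\setminus T_Z(\varepsilon_1)}\|f\|^2 .$$
Both sides descend to $Y$ with the same degree. Up to null sets, the regions on the right have disjoint images in $Y'$. Sum over $Z$. ∎

### 6.3. The proof of Proposition 6.1

A nontrivial element of $Z$ moves a point by a distance $d$ satisfying $2\sinh(d/2)\ge\frac2\pi\ell_Z$. Hence there is an absolute $\delta>0$ such that every element of order greater than $2$ moves each point above $Y'$ by at least $\delta$.

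The product of two distinct involutions is hyperbolic. So at most one involution moves such a point by less than $\delta/2$.

Let $f_1,\dots,f_k$ be orthonormal in $M'$. Lemma 6.2, with $m=2$ and $r=\delta/4$, gives
$$\sum_i\|f_i\|^2\ll\dim\rho\quad\text{on }Y'.$$
With $m=1$ and $r=R$, it gives
$$\sum_i\|f_i\|^2\ll\frac{\dim\rho}{R}\quad\text{outside }Y_R(\Gamma).$$
By Lemma 6.3,
$$k\le2\int_{Y'}\sum_i\|f_i\|^2\ll\dim\rho\cdot\mathcal E_R(\Gamma).$$
By (6.2), the codimension of $M'$ satisfies the same bound. ∎
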